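\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}

\title[Evaluation of Hecke $L$-functions]{Fast evaluation of zeta and $L$-functions of number fields and the Hilbert modular group}
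\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Dedekind zeta function, the partial zeta functions and the Hecke $L$-functions of a fixed number field of degree $n$ can be evaluated at height $t$, with polynomially small error, in $O(t^{3n/10+\varepsilon})$ bit operations. The approximate functional equation needs about $t^{n/2}$ terms. Thus the square root of the analytic conductor can be beaten by the same power in every degree.

We decompose a smoothed Dirichlet series into short lattice sums and reduce them modulo the Hilbert modular group. Sums which become close after the reduction share one table of values. The tables are built recursively over a bounded number of scales.

The algorithm is deterministic and uniform in the Hecke character. We apply it also to characters of large weight and of large prime power conductor.
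\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $K$ of degree $n$. Numerical work on the Dedekind zeta function $\zeta_K(s)$, and more generally on the Hecke $L$-functions
$$
L(s,\chi)=\sum_{\fb\subset O_K}\frac{\chi(\fb)}{N\fb^{s}},
$$
rests on their evaluation inside the critical strip. The general tool is the approximate functional equation (cf.\ \cite{Dok}, \cite{Rub}). Its length is about the square root of the analytic conductor, which is $t^{n/2}$ for a fixed $\chi$ at $s=1/2+it$. When many neighbouring values are wanted, this cost can be shared among them (\cite{OS}, \cite{Booker}). That does not help with a single value, and it is a basic problem to decide for which $L$-functions a single value can be computed faster by a power of the conductor.

The best understood case is $K=\Q$. For the Riemann zeta function, Sch\"onhage \cite{Sch} lowered the exponent $1/2$ to $3/8$. Heath-Brown and Hiary reached $1/3$, the latter by a fast algorithm for truncated theta sums (\cite{H1}, \cite{H2}). Hiary then obtained $4/13$ by treating certain cubic exponential sums \cite{H2}. In \cite{H3} he extended the exponent $1/3$ to Dirichlet $L$-functions with a sufficiently power-full modulus.

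Much less is known in higher degree. Vishe \cite{Vishe} computed the $L$-function of a fixed holomorphic or Maass cusp form in time $t^{7/8+\varepsilon}$. Through the associated dihedral forms, this applies to Hecke characters of quadratic fields. He also raised the problem of extending the method to $L$-functions of higher rank. To our knowledge, no power saving over the approximate functional equation has been published for the Hecke $L$-functions of a field of degree $n\ge3$, apart from what follows by factoring them into $L$-functions of smaller degree.

In this article we obtain such a saving for every number field, with an exponent that does not deteriorate with the degree. We need some notation to state it. Put
$$
V=K\otimes\R=\prod_{\nu\mid\infty}K_\nu,\qquad |x|=\max_\nu|x_\nu|,\qquad e(x)=\exp(2\pi i\Tr x).
$$
Let $\chi$ be a primitive unitary Hecke character of conductor $\ff=\prod\fp^{a_\fp}$. For $x\in K^\times$ prime to $\ff$ write $\chi((x))=\chi_f(x)\chi_\infty(x)$, with characters $\chi_f$ of $(O_K/\ff)^\times$ and $\chi_\infty$ of $V^\times$. For $s=\sigma+it$ there is a unique $\kappa\in V$ such that
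$$
\chi_\infty(x)|Nx|^{-it}=e(\kappa\log x)\quad\text{for $x\in V$ near $1$.}
$$
We set
$$
q=N\ff,\qquad \ff_0=\prod\fp^{\lceil a_\fp/3\rceil},\qquad q_0=N\ff_0,\qquad T=\prod_\nu(2+|\kappa_\nu|)^{[K_\nu:\R]}.
$$
Up to a bounded factor, $C=qT$ is the analytic conductor of $L(s,\chi)$.

\begin{thm}\label{main}
Fix $K$ and $\lambda,\varepsilon>0$. Let $\chi$ be as above and $0\le\Re s\le1$. If $L(\cdot,\chi)$ has a pole, assume that its distance from $s$ is at least $1$. There is a deterministic algorithm which computes $L(s,\chi)$ with error $O(C^{-\lambda})$ in
$$
O\big((q_0+q_0^{9/10}\,T^{3/10})\,C^{\varepsilon}\big)
$$
bit operations. The implied constants depend only on $K$, $\lambda$ and $\varepsilon$.

In particular, for $t\ge2$ the value $\zeta_K(1/2+it)$, and the value $L(1/2+it,\chi)$ for any fixed $\chi$, can be computed with error $O(t^{-\lambda})$ in $O(t^{3n/10+\varepsilon})$ bit operations.
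\end{thm}

The way $\chi$ is given to the algorithm is specified in Sec.~\ref{model}. Since $3/10<4/13$, the theorem is of use even for abelian fields, where $\zeta_K$ is a product of Dirichlet $L$-functions.

We deduce Thm.~\ref{main} from a statement on the simultaneous evaluation of lattice sums. By a \emph{test function} we mean a smooth function on $V$, supported in $|u|\le1$, whose derivatives of each fixed order are $O(1)$ and can be evaluated in polynomial time.

\begin{thm}\label{sums}
Fix a fractional ideal $\fa$ of $K$ and $\lambda,\varepsilon,B>0$. Let $C\ge2$ and $1\le m\le C^B$, and let $\tau\in V$ satisfy $1000\le|\tau_\nu|\le C^B$ for all $\nu$. Consider $m$ sums of the form
\begin{equation}\label{basic}
\sum_{y\in\fa}e(\alpha y^2+\beta y)\,e\big(\tau\log(a+by)\big)\,w\big(10\log(a+by)\big),
\end{equation}
each with its own test function $w$ and its own parameters $\alpha,\beta,a\in V$ and $b\in V^\times$. Suppose that $|\alpha|,|\beta|,|a|,|b|,|b^{-1}|\le C^B$. Then all of these sums can be computed with error $O(C^{-\lambda})$ in a total of
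$$
O\big((m+m^{9/10}|N\tau|^{3/10})\,C^\varepsilon\big)
$$
bit operations.
\end{thm}

In \eqref{basic}, a term is understood to be $0$ unless $a+by=\exp(u/10)$ with $|u|\le1$.

The exponent $3/10$ arises as follows. Suppose that $m=1$ and $|\tau_\nu|\asymp t$ for all $\nu$. We cut the sum into $\eta^{-n}$ pieces of relative width $\eta$. After an affine symplectic change of variables, each piece is the pairing of a translated lattice in $V^2$ with a standard function, whose position and frequency both have size $\rho=(t\eta^3)^{1/2}$. The lattice is an $O_K$-module. So it depends on three linear parameters and two translation parameters at each place. One linear parameter can be removed by sliding the piece. The other two have to be known to precision $\rho^{-2}$, and the translations to precision $\rho^{-1}$. Hence there are only about $\rho^{6n}$ essentially different pieces. The two counts agree at $\eta=t^{-3/10}$.

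Several ingredients come from earlier work. Cutting a zeta sum into short blocks and precomputing tables for them goes back to Sch\"onhage and Hiary. Coincidences between blocks under the modular group are the basis of the Bombieri--Iwaniec method \cite{BI}. Theta sums are treated through the Weil representation in the work of Marklof \cite{Mar}. The passage to residue classes modulo $\ff_0$ follows Hiary's use of the Postnikov formula in \cite{H3}. The closest method is that of Vishe \cite{Vishe}. He reduces segments of a long horocycle to a fundamental domain, groups nearby segments, and treats each group by Taylor expansion.

We depart from \cite{Vishe} and \cite{H2} in three respects. First, we work with affine $O_K$-lattices of rank two. Their space has dimension $5n$, whereas general $n$-dimensional theta sums depend on about $n^2$ parameters. This is why the saving does not shrink as $n$ grows. Second, we identify pieces which differ by a slide, and we fill each table from the tables of the next scale instead of summing directly. A table then costs only $C^\varepsilon$ operations. Third, we show that the additional pieces occurring near the cusps are negligible. As a result, no equidistribution theorem is needed.

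The paper is organized as follows. We express $L(s,\chi)$ by sums of the form \eqref{basic} in Sec.~\ref{Lsums}. We then collect what we need about Gaussian sums and the Hilbert modular group (Sec.~\ref{Weil}--\ref{reduction}). The sums are decomposed and put in a normal form in Sec.~\ref{decomposition}, and Thm.~\ref{sums} is proved in Sec.~\ref{evaluation}. The treatment of the cusps is postponed to Sec.~\ref{negligible}. The proof of Thm.~\ref{main} and some examples are given in Sec.~\ref{application}.

\section{Hecke $L$-functions and lattice sums}\label{Lsums}

\subsection{Conventions}\label{model}

Operations and elementary functions on $V$ are taken coordinatewise. The trace and the norm of $K$ are extended to $V$. Taking real and imaginary parts, we identify $V$ with $\R^n$ and write $x\cdot y$ for the standard scalar product.

We count bit operations on a random access machine. We may assume that $C$ is large. A quantity is \emph{polynomially bounded} if its absolute value is at most $C^{O(1)}$, and a computation is \emph{fast} if it takes $(\log C)^{O(1)}$ operations. In fixed dimension, linear algebra over $\Z$ and LLL reduction \cite{LLL} are fast on polynomially bounded data.

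Real numbers are stored with $(\log C)^3$ bits. The loop in Lemma~\ref{gauss} loses $O(\log^2C)$ bits. Every other step loses $O(\log C)$ bits, and these steps are nested to bounded depth. So rounding errors can be ignored. In every comparison of real numbers below, either outcome is acceptable when the numbers are very close. All fixed cutoff functions are built from $\exp(-1/x)$, so that they and their derivatives can be evaluated fast.

The input of Thm.~\ref{main} consists of $s$, the factored ideal $\ff$, the parameters of $\chi_\infty$, and a routine which evaluates $\chi(\fb)$ fast when $N\fb$ is polynomially bounded. For bounded $\ff$, such a routine is obtained by writing $\fb$ as a principal ideal times an ideal from a fixed list.

\subsection{Smoothing}

Fix a smooth function $\psi$ supported in $[-1,1]$ with $\sum_{k\in\Z}\psi(y-k)=1$. The function
$$
\varphi(y)=\sum_{k\le0}\psi(n^{-1}\log_2y-k)
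$$
equals $1$ for $0<y\le1$ and $0$ for $y\ge2^n$. Its Mellin transform $\tilde\varphi$ has a single pole, at $0$ and with residue $1$, and decays rapidly in vertical strips. We have
$$
\sum_\fb\frac{\chi(\fb)}{N\fb^s}\varphi\Big(\frac{N\fb}X\Big)=\frac1{2\pi i}\int_{(2)}L(s+z,\chi)X^z\tilde\varphi(z)\,dz.
$$
Move the contour to $\Re z=-1$. By the convexity bound, the new integral is $O(C^2/X)$. If $L(s+z,\chi)$ has a pole at $z=z_0$, then $|z_0|\ge1$ and $C\asymp|z_0|^n$. The residue there is $O_A(XC^{-A})$ for every $A$. Hence, for $X=2^{nh}\asymp C^{\lambda+2}$ with $h\in\Z$, the sum on the left is $L(s,\chi)+O(C^{-\lambda})$.

Let $u_1,\dots,u_{r-1}$ be fundamental units. Their images and the image of $2$ under $x\mapsto(\log|x_\nu|)_\nu$ form a basis of $\R^r$. Let $l_1(x),\dots,l_r(x)$ be the coordinates of the image of $x\in V^\times$ in this basis. Then $l_r(x)=n^{-1}\log_2|Nx|$. The function $\Psi(x)=\prod_i\psi(l_i(x))$ is smooth with compact support in $V^\times$, and
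$$
\sum_{u\in O_K^\times}\Psi(ux)=w_K\,\psi(l_r(x)),
$$
where $w_K$ is the number of roots of unity in $K$. Let $\fc$ run over fixed representatives of the ideal classes. Writing $\fb=x\fc^{-1}$, we obtain
\begin{equation}\label{smoothed}
L(s,\chi)=\frac1{w_K}\sum_\fc\sum_{k=0}^h\ \sum_{0\ne x\in\fc}\frac{\chi(x\fc^{-1})}{N(x\fc^{-1})^s}\,\Psi\Big(\frac{x}{2^kN\fc^{1/n}}\Big)+O(C^{-\lambda}).
\end{equation}

\subsection{Residue classes}

Choose nonzero polynomially bounded representatives $x_0$ of $\fc/\ff_0\fc$. Only those for which $x_0\fc^{-1}$ is prime to $\ff$ contribute to \eqref{smoothed}. For such an $x_0$ and $y\in\ff_0\fc$ with $x_0+y\ne0$, we have
$$
\chi((x_0+y)\fc^{-1})=\frac{\chi(x_0\fc^{-1})}{\chi_\infty(x_0)}\,\chi_f(1+y/x_0)\,\chi_\infty(x_0+y).
$$

\begin{lem}\label{postnikov}
One can find fast polynomially bounded $\alpha,\beta\in V$ such that $\chi_f(1+y/x_0)=e(\alpha y^2+\beta y)$ for all $y\in\ff_0\fc$.
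\end{lem}
\begin{proof}
Recall that $\ff\mid\ff_0^3$. So $v\mapsto\chi_f(1+v/x_0^2)$ is a character of the additive group $(\ff_0\fc)^2$. Write it as $e(-2\alpha v)$. For $y,y'\in\ff_0\fc$,
$$
\Big(1+\frac y{x_0}\Big)\Big(1+\frac{y'}{x_0}\Big)\equiv\Big(1+\frac{y+y'}{x_0}\Big)\Big(1+\frac{yy'}{x_0^2}\Big)\pmod\ff.
$$
Therefore $\chi_f(1+y/x_0)e(-\alpha y^2)$ is a character $e(\beta y)$ of $\ff_0\fc$. We find $\alpha$ and $\beta$ by evaluating the two characters on $\Z$-bases.
\end{proof}

Choose $\tau\in V$ with $|\tau-\kappa|\ll1$ and $|\tau_\nu|\ge1000$ for all $\nu$. Then $|N\tau|\asymp T$.

\begin{prop}\label{Ltosums}
Up to $O(C^{-\lambda})$, the value $L(s,\chi)$ is a linear combination of $O(q_0\log C)$ sums of the form \eqref{basic} with this $\tau$. The ideals $\fa$ belong to a finite list depending only on $K$. The coefficients and the parameters $\alpha,\beta,a,b^{\pm1}$ are polynomially bounded, and each is computed fast.
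\end{prop}
\begin{proof}
Write $\Psi$ as a finite sum of smooth functions $\Psi_i$, where $\Psi_i$ is supported in $\{x_i\exp(u/10):|u|\le1\}$ for a fixed $x_i\in V^\times$. By LLL we find $0\ne f\in\ff_0\fc$ with $|f|^n\ll N(\ff_0\fc)$. Then $\fa=f^{-1}\ff_0\fc$ contains $O_K$ with bounded index, so it belongs to a finite list.

In \eqref{smoothed} put $x=x_0+fy$ with $y\in\fa$, and define $a,b$ by
$$
x=2^kN\fc^{1/n}x_i\,(a+by).
$$
By Lemma~\ref{postnikov}, the terms belonging to a given $(\fc,k,i,x_0)$ form a multiple of a sum \eqref{basic}. Its test function is
$$
w(u)=\Psi_i\big(x_i\exp(u/10)\big)\,|N\exp(u/10)|^{-\sigma}\,e\big((\kappa-\tau)u/10\big).\qedhere
$$
\end{proof}

\section{Weil representation and Gaussian sums}\label{Weil}

From here to the end of Sec.~\ref{negligible} we are in the setting of Thm.~\ref{sums}. For a Schwartz function $f$ on $V$, put
$$
\Theta(f)=\sum_{y\in\fa}f(y).
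$$

\subsection{Operators and their symbols}

We recall some standard facts (cf.\ \cite[Ch.~1 and 4]{Fol}). For $z=(a,b)\in V^2$, regarded as a column vector, let
$$
W(z)f(x)=e\big(b(x-a/2)\big)f(x-a).
$$
These operators satisfy
\begin{equation}\label{comm}
W(z)W(z')=\exp(2\pi i[z,z'])\,W(z')W(z),\qquad [z,z']=\Tr(ba'-ab').
\end{equation}
Let $F$ be the unitary Fourier transform with kernel $e(-xy)$. For $c\in V$ and $d\in V^\times$, put
$$
Q_cf(x)=e(cx^2/2)f(x),\qquad D_df(x)=|Nd|^{-1/2}f(x/d),\qquad B_c=F^{-1}Q_{-c}F.
$$
Conjugation by these three operators sends $W(v)$ to $W(gv)$, where $g$ is respectively
$$
\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad\begin{pmatrix}d&0\\0&d^{-1}\end{pmatrix},\qquad\begin{pmatrix}1&c\\0&1\end{pmatrix}.
$$
Consider the group generated by the $W(z)$, $Q_c$, $D_d$, $B_c$ and the nonzero scalars. Each of its elements has the form $U=W(z)U_g$, where $U_gW(v)U_g^{-1}=W(gv)$ for some $g\in\SL_2(V)$. We call $(g,z)$ the \emph{symbol} of $U$, and $g$ its \emph{linear part}. Symbols multiply like the affine maps $v\mapsto gv+z$, and the symbol determines $U$ up to a scalar.

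We say that $U$ is \emph{moderate} if it is given as a product of $O(1)$ generators such that the parameters of these generators and of their inverses are polynomially bounded. Every polynomially bounded pair $(g,z)$ is the symbol of a moderate operator, which is found fast by Gaussian elimination.

Put $\|f\|_*=\sum_{|\mu|+|\mu'|\le2n+2}\|x^\mu\partial^{\mu'}f\|_{L^2}$. The Sobolev inequality gives $\Theta(f)\ll\|f\|_*$. A moderate operator is a scalar multiple of a unitary one. It conjugates each $x_i$ and $\partial_i$ into a combination of these operators and the identity, with polynomially bounded coefficients. Hence
\begin{equation}\label{apriori}
\Theta(Uf)\ll C^{O(1)}\|f\|_*\qquad\text{for moderate $U$.}
\end{equation}

\subsection{Gaussian sums}

Let $G(x)=\exp(-\pi\,x\cdot x)$. The next lemma is the classical evaluation of a Riemann theta function by Siegel reduction (cf.\ \cite{Dec}, \cite{EK}). We include the argument for the sake of the running time.

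\begin{lem}\label{gauss}
For moderate $U$ and fixed $A$, the number $\Theta(UG)$ can be computed fast with error $O(C^{-A})$.
\end{lem}
\begin{proof}
The generators act on Gaussians by explicit formulas. In the coordinates given by a $\Z$-basis of $\fa$, we therefore find
$$
UG(x)=c\exp\big(\pi i(x-a)^tZ(x-a)+2\pi i\,b^tx\big).
$$
Here $a,b\in\R^n$, the matrix $Z$ is symmetric with $Y=\Im Z>0$, and $c,a,b,Z,Y^{-1}$ are polynomially bounded. Three operations preserve both this shape and the sum over $\Z^n$:
\begin{enumerate}
\item a unimodular change of variables;
\item multiplication by $\exp\big(\pi i(x^tSx-\sum_iS_{ii}x_i)\big)$, with $S$ symmetric and integral;
\item the Fourier transform in $x_1$, by Poisson summation.
\end{enumerate}
Use (1) to make $Y$ LLL-reduced, and (2) to get $|\Re Z_{ij}|\le0.6$. If $|Z_{11}|<0.9$, apply (3) and repeat. Otherwise stop.

Operation (3) multiplies $\det Y$ by $|Z_{11}|^{-2}$. The positive quadratic form $(Zk+l)^*Y^{-1}(Zk+l)$ in $(k,l)\in\Z^{2n}$ changes only by a unimodular substitution under each operation. So its minimum stays at least $C^{-O(1)}$. Its restriction to $k=0$ is $Y^{-1}$, and Minkowski's theorem gives $\det Y\le C^{O(1)}$ throughout. Hence there are $O(\log C)$ rounds. These bounds also show that $Z$ and $Y^{-1}$ are polynomially bounded after (1) and (2) in each round. As $a$ and $b$ can be reduced modulo $\Z^n$, a round loses $O(\log C)$ bits.

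At the end $Y$ is LLL-reduced and $Y_{11}\ge0.6$. So its least eigenvalue is $\gg1$, and it suffices to add the terms with $|x-a|\ll_A\sqrt{\log C}$.
\end{proof}

\subsection{Invariance}

Let $\fa^*$ be the dual of $\fa$ under the trace form, and put $\Lambda=\fa\oplus\fa^*\subset V^2$. The form $[\ ,\ ]$ is integral on $\Lambda$ and invariant under $\SL_2(V)$. Let $\Gamma$ be the group of all $\gamma\in\SL_2(K)$ which preserve $\Lambda$ and act trivially on $\Lambda/2\Lambda$. It is a congruence subgroup of a Hilbert modular group.

\begin{lem}\label{invariance}
Let $U$ have symbol $(g,z)$.
\begin{enumerate}
\item If $U'$ has symbol $(g\gamma,z+v)$ with $\gamma\in\Gamma$ and $v\in g\Lambda$, then
$$
\Theta\circ U'^{-1}=\frac{\Theta(U'^{-1}UG)}{\Theta(G)}\ \Theta\circ U^{-1}.
$$
\item If $v\in g\Lambda$, then $\Theta\circ U^{-1}W(2v)=\exp(4\pi i[v,z])\,\Theta\circ U^{-1}$.
\end{enumerate}
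\end{lem}
\begin{proof}
For $l=(a,b)\in\Lambda$ we have $\Theta\circ W(l)=e(ab/2)\Theta$. The sign $e(ab/2)$ depends only on $l$ modulo $2\Lambda$. Together with \eqref{comm}, this gives (2).

These relations determine the tempered distribution $\Theta$ up to a scalar. Indeed, those with $a=0$ force it to be a sum of point masses on $\fa$, and those with $b=0$ force the masses to be equal. Now $U'^{-1}U$ has its symbol in $\Gamma\times\Lambda$. So $\Theta\circ U'^{-1}U$ satisfies the same relations and is a multiple of $\Theta$. Evaluating at $G$ gives (1).
\end{proof}

Note that $\Theta(G)\ge1$. For moderate $U$ and $U'$, the factor in (1) is thus polynomially bounded by \eqref{apriori}, and it is computed fast by Lemma~\ref{gauss}.

\section{Reduction modulo the Hilbert modular group}\label{reduction}

We need an algorithmic form of the reduction theory of $\Gamma$ (cf.\ \cite[Ch.~I]{vdG}).

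\begin{lem}\label{reduce}
For each fixed $B'$ there is a list $\mathcal H\subset\SL_2(V)$ of $O(\log C)$ polynomially bounded matrices with the following property. Given $g\in\SL_2(V)$ with entries bounded by $C^{B'}$, one can find fast $\gamma\in\Gamma$ and $h\in\mathcal H$ such that $g\gamma=\omega h$, where all entries of $\omega-1$ are bounded by $1/10$.
\end{lem}
\begin{proof}
Write $\|\cdot\|$ for the Euclidean norm on $V^2$, and $\|\cdot\|_\nu$ for the norm of the component in $K_\nu^2$. By LLL we find $0\ne v\in\Lambda$ such that $\delta=\|gv\|$ is within a bounded factor of the minimum of $g\Lambda$. Then $C^{-O(1)}\le\delta\ll1$.

Let $\fb=\{x\in K:xv\in\Lambda\}$, which contains $O_K$. The lattice $\fb\,gv$ has rank $n$ and minimum $\gg\delta$. By Minkowski's theorem,
$$
\delta^n\ll N\fb\prod_\nu\|gv\|_\nu^{[K_\nu:\R]}.
$$
Since $N\fb\le1$ and $\|gv\|_\nu\le\delta$, the index $M=[\fb:O_K]$ is bounded and $\|gv\|_\nu\asymp\delta$ for every $\nu$.

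The ideal $\det(v,\Lambda)=\fb^{-1}\fa\fa^*$ contains $M$. So we can find $v'\in M^{-1}\Lambda$ with $\det(v,v')=1$. The orthogonal projection of $gv'$ to $V\,gv$ is $x\,gv$ for some $x\in V$. After subtracting an $O_K$-multiple of $v$ from $v'$, we have $|x|\ll1$. The orthogonal component has length $\|gv\|_\nu^{-1}$ at $\nu$. Hence $\|gv'\|\ll\delta^{-1}$. For an integer $0\le k\ll\log C$ with $2^{-k}\asymp\delta$, it follows that
$$
g\cdot(v,v')\in\Omega\begin{pmatrix}2^{-k}&0\\0&2^k\end{pmatrix},
$$
where $\Omega\subset\SL_2(V)$ is a fixed compact set.

The matrix $(v,v')\in\SL_2(K)$ has bounded denominators, so there are finitely many possibilities for the lattice $(v,v')^{-1}\Lambda$. The group $\Gamma$ has finite index in the stabilizer of $\Lambda$. Therefore $(v,v')=\gamma\xi$ with $\gamma\in\Gamma$ and $\xi$ in a fixed finite set, and we find $\xi$ by trial. Let $\omega_0$ run over a fixed, sufficiently fine finite net in $\Omega$. We take for $\mathcal H$ the list of all matrices $\omega_0\operatorname{diag}(2^{-k},2^k)\,\xi^{-1}$.
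\end{proof}

\section{Decomposition of the sums and normal form}\label{decomposition}

\subsection{Scales}

Fix an integer $J\ge1$ and a small $\theta>0$ with $2^J\theta\le1$. Both will be chosen in Sec.~\ref{evaluation}. For $0\le j\le J$, define $\eta_j,\rho_j\in V$ and a number $R_j$ by
$$
\eta_{j,\nu}=\frac1{10}\Big(\frac{|\tau_\nu|}{1000}\Big)^{-j/(3J)},\qquad\rho_{j,\nu}=\big(|\tau_\nu|\,\eta_{j,\nu}^3\big)^{1/2},\qquad R_j=C^{2^j\theta}.
$$
Thus $\eta_{j,\nu}\le1/10$, $\rho_{j,\nu}\ge1$, $\rho_J=1$ and $R_{j+1}=R_j^2$. We refer to $j$ as the \emph{level}, and we drop it from $\eta,\rho,R$ when it is fixed.

Write $\|w\|_i$ for the $C^i$-norm of $w$. We say that $w$ \emph{has frequency $R$} if $\|w\|_i\ll_iR^i$ for every $i\ge0$, and $w$ and its derivatives of each fixed order can be evaluated fast.

For smooth $w$ supported in $|u|\le5$, put
$$
E_jw(x)=e(\tau\log x)\,w(\eta_j^{-1}\log x)
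$$
on $\{\exp(\eta_ju):|u|\le5\}$, and $E_jw(x)=0$ elsewhere. Define a moderate operator $H_j$ by
$$
H_jf(y)=e\big(-\tau(h-h^2/2)\big)f(1+h),\qquad h=\eta_jy/\rho_j,
$$
and let $P_j=H_jE_j$. Explicitly,
\begin{equation}\label{packet}
P_jw(y)=e\big(\tau(\log(1+h)-h+h^2/2)\big)\,w\big(\eta_j^{-1}\log(1+h)\big).
\end{equation}
The numbers that we shall compute are
$$
S_j(U,w)=\Theta(U^{-1}P_jw),\qquad\text{$U$ moderate.}
$$
The summand of \eqref{basic} is $e(\alpha y^2+\beta y)\,E_0w(a+by)$. So every sum \eqref{basic} equals $S_0(U,w)$ for an explicit moderate $U$. By \eqref{apriori},
\begin{equation}\label{Sbound}
S_j(U,w)\ll C^{O(1)}\|w\|_{2n+2}.
\end{equation}

The next lemma says that $P_jw$ has size $\rho$ in both position and frequency.

\begin{lem}\label{size}
Let $y_i$ be a real coordinate of $K_\nu$. Let $X$ be multiplication by $y_i$, or $\partial/\partial y_i$. For $w$ supported in $|u|\le3$,
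$$
XP_jw=\rho_\nu\,P_j(X'w).
$$
Here $X'$ is an explicit differential operator of order at most $1$, whose coefficients have derivatives $O(1)$ of each fixed order on $|u|\le3$.
\end{lem}
\begin{proof}
We work at the place $\nu$, where $1+h=\exp(\eta u)$. The functions $h/\eta=(\exp(\eta u)-1)/\eta$ and $(1+h)^{-1}$ of $u$ have bounded derivatives, uniformly in $\eta$. As $y=\rho h/\eta$, this settles the case of multiplication. For the derivative, use \eqref{packet} together with
$$
\frac{d}{dy}\,\tau\Big(\log(1+h)-h+\frac{h^2}2\Big)=\rho\,\frac{\tau}{|\tau|}\,\frac{(h/\eta)^2}{1+h},\qquad\frac{du}{dy}=\frac1{\rho(1+h)},
$$
and recall that $\rho\ge1$.
\end{proof}

\subsection{Sliding and subdivision}

Let $p\in V$ with $|p|\le4$, and put $d=\exp(\eta_jp)$. Then $D_dE_jw$ is an explicit scalar multiple of $E_j(w(\cdot-p))$. Hence a suitable multiple $\Phi_p$ of $H_jD_dH_j^{-1}$ is moderate and satisfies
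\begin{equation}\label{slide}
\Phi_pP_jw=P_j\big(w(\cdot-p)\big)
\end{equation}
whenever both sides are defined. The linear part of $H_j$ is $\operatorname{diag}(\rho/\eta,\eta/\rho)\left(\begin{smallmatrix}1&0\\\tau&1\end{smallmatrix}\right)$. So the linear part of $\Phi_p$ is
\begin{equation}\label{slidematrix}
\phi_p=\begin{pmatrix}d&0\\\iota\,(d-d^{-1})/\eta&d^{-1}\end{pmatrix},\qquad\iota_\nu=\tau_\nu/|\tau_\nu|.
\end{equation}
This matrix is bounded, uniformly in $\eta$.

\begin{lem}\label{subdivide}
Let $j<J$ and let $U$ be moderate. There are $O(N(\eta_j/\eta_{j+1}))$ explicit moderate operators $U_p$ with the following property. For every $w$ of frequency $R_{j+1}$ supported in $|u|\le3$,
$$
S_j(U,w)=\sum_pS_{j+1}(U_p,w_p),
$$
where each $w_p$ has frequency $R_{j+1}$ and is supported in $|u|\le1$. The operators $U_p$ do not depend on $w$.
\end{lem}
\begin{proof}
Put $r=\eta_j/\eta_{j+1}$, so that $r_\nu\ge1$. Let $p$ run over the points of $(2r)^{-1}\Z^n$ with $|p|\le4$, and set
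$$
w_p(u)=w(p+u/r)\prod_{i=1}^n\psi(2u_i).
$$
Then $w(u)=\sum_pw_p(r(u-p))$. We also have $E_j(w_p(r\,\cdot))=E_{j+1}w_p$. By \eqref{slide}, the lemma holds with $U_p=H_{j+1}H_j^{-1}\Phi_p^{-1}U$.
\end{proof}

\subsection{Labels}\label{labels}

Fix a level $j<J$. We now define a finite set of standard symbols $(g_0,z_0)$, called \emph{labels}.

The linear part is $g_0=b_0h$ with $h\in\mathcal H$. The matrix $b_0$ is upper triangular and lies in a fixed, sufficiently large compact subset of $\SL_2(V)$. We require the real coordinates at $\nu$ of its first row to be multiples of $\rho_\nu^{-2}R^{-3}$. The number of choices for $g_0$ is
\begin{equation}\label{linearcount}
O\big(R^{6n}(N\rho)^4\log C\big).
\end{equation}

For each $g_0$, let $v_1,\dots,v_{2n}$ be the basis of $g_0\Lambda$ which a fixed LLL routine produces for the norm $v\mapsto\|\rho v\|$. Put
$$
\ell_i=R^3\|\rho v_i\|,\qquad m_i=\lceil\ell_i\rceil.
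$$
The lattice $\rho g_0\Lambda$ has covolume $\asymp(N\rho)^2$, so
\begin{equation}\label{product}
\prod_{i=1}^{2n}\ell_i\ll R^{6n}(N\rho)^2.
\end{equation}
The translation part of a label is a point $z_0=\sum_i(k_i/m_i)v_i$ with integers $0\le k_i<m_i$.

A label $L$ is described by $O(\log C)$ bits. We attach to it, by a fixed rule, a moderate operator $U_L$ with symbol $L$. The set of all labels is never enumerated.

\begin{prop}\label{normal}
Given a moderate $U$, one can find fast a label $L$, a polynomially bounded number $c_0$, elements $p,c,d\in V$ and a vector $z'\in V^2$ such that
$$
|p|\le1,\qquad|\rho^2c|+|\rho^2(d-1)|+\|\rho z'\|\ll R^{-3},
$$
and
\begin{equation}\label{normalform}
\Theta\circ U^{-1}=c_0\ \Theta\circ U_L^{-1}\,W(-z')\,B_{-c}\,D_d^{-1}\,\Phi_p^{-1}.
\end{equation}
\end{prop}
\begin{proof}
Let $g$ be the linear part of $U$, and write $g\gamma=\omega h$ as in Lemma~\ref{reduce}. Then $|\omega_{21}/\omega_{11}|\le1/9$. Define
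$$
p=-\frac1{2\eta}\log\Big(1-\frac{\eta\,\omega_{21}}{\iota\,\omega_{11}}\Big).
$$
We have $|p|\le1$. By \eqref{slidematrix}, the first columns of $\phi_p$ and $\omega$ are proportional at each place. So $b=\phi_p^{-1}\omega$ is upper triangular and lies in a fixed compact set.

Round the first row of $b$ to obtain $b_0$, and let $g_0=b_0h$. Then $bb_0^{-1}$ is the linear part of $D_dB_c$ for some $c,d$ which satisfy the stated bounds. The operator $(\Phi_pD_dB_c)^{-1}U$ has a symbol of the form $(g_0\gamma^{-1},z)$.

Express $z$ in the basis $v_i$. Reduce the $i$th coordinate modulo $1$ and round it to a multiple of $1/m_i$. This gives $z=z'+z_0+v$, where $v\in g_0\Lambda$, the pair $L=(g_0,z_0)$ is a label, and
$$
\|\rho z'\|\le\sum_i\|\rho v_i\|/m_i\le2nR^{-3}.
$$
Now $U'=(\Phi_pD_dB_cW(z'))^{-1}U$ has symbol $(g_0\gamma^{-1},z_0+v)$. By Lemma~\ref{invariance}(1), $\Theta\circ U'^{-1}=c_0\,\Theta\circ U_L^{-1}$ with a polynomially bounded $c_0$ that is computed fast. This is \eqref{normalform}.
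\end{proof}

We call this $L$ the label of $U$ at level $j$.

\section{Evaluation of the lattice sums}\label{evaluation}

In this section and the next, $A$ is a large fixed integer which controls all truncations. An error is \emph{negligible} if it is $O_A(C^{O(1)}R_0^{-A})$, where the exponent $O(1)$ does not depend on $A$. Exponents written as $O_n(1)$ depend only on $n$.

\subsection{Tables}

Fix a smooth function $\Upsilon$ supported in $|u|\le3$ and equal to $1$ on $|u|\le2$. For $k\in\Z^n$ put
$$
\Upsilon_k(u)=\Upsilon(u)\exp(2\pi i\,k\cdot u/8).
$$
The \emph{table} of a label $L$ at level $j<J$ is the list of numbers
$$
S_j(U_L,\Upsilon_k),\qquad\max_i|k_i|\le R_j^2.
$$
The functions $\Upsilon_k$ occurring here have frequency $R_{j+1}$.

\begin{prop}\label{lookup}
Let $j<J$, and let $U$ be moderate with label $L$. Let $w$ have frequency $R=R_j$ and be supported in $|u|\le1$. Up to a negligible error, $S_j(U,w)$ is a linear combination of the entries of the table of $L$. The coefficients are $O_A(C^{O(1)})$, and they can be computed in $R^{O_n(1)}(\log C)^{O(1)}$ operations.
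\end{prop}
\begin{proof}
Apply \eqref{normalform} to $P_jw$. By \eqref{slide}, the operator $\Phi_p^{-1}$ replaces $w$ by $w_1=w(\cdot+p)$, which is supported in $|u|\le2$.

Each of $D_d^{-1}$, $B_{-c}$ and $W(-z')$ has the form $\exp X$, where $\exp(\xi X)$ is moderate for $0\le\xi\le1$. By the bounds in Prop.~\ref{normal}, $X$ is a polynomial of degree at most $2$ in the operators $\rho_\nu^{-1}y_i$ and $\rho_\nu^{-1}\partial/\partial y_i$, with coefficients $O(R^{-3})$. Here $\nu$ denotes the place to which $y_i$ belongs. Lemma~\ref{size} gives $XP_j=P_j\tilde X$ for a differential operator $\tilde X$ such that
$$
\|\tilde X^lw_1\|_i\ll R^{-3l}\|w_1\|_{i+2l}\ll R^{i-l}
$$
for all fixed $i$ and $l$. Taylor's formula in the Schwartz space reads
$$
\exp(X)P_jw_1=P_j\Big(\sum_{l<A}\frac{\tilde X^lw_1}{l!}\Big)+\int_0^1\frac{(1-\xi)^{A-1}}{(A-1)!}\exp(\xi X)P_j\tilde X^Aw_1\,d\xi.
$$
The integral makes a negligible contribution by \eqref{Sbound}. The function in parentheses again has frequency $R$ and is supported in $|u|\le2$. After three such steps we find that $S_j(U,w)-c_0S_j(U_L,w_2)$ is negligible, for an explicit $w_2$ of the same kind.

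Let $a_k$ be the Fourier coefficients of $w_2$ on the cube $[-4,4]^n$. Then $w_2=\sum_ka_k\Upsilon_k$, and $a_k\ll_i\min(1,(R/|k|)^i)$ for every $i$. By \eqref{Sbound}, the terms with $\max|k_i|>R^2$ are negligible. The remaining $a_k$ are computed by Riemann sums with $\lceil3R^2\rceil$ points in each direction. The error in such a Riemann sum is a sum of coefficients with $\max|k_i|>R^2$, so it is negligible as well.
\end{proof}

At the last level no table is needed.

\begin{prop}\label{last}
Let $U$ be moderate, and let $w$ have frequency $R=R_J$ and be supported in $|u|\le1$. Then $S_J(U,w)$ can be computed with negligible error in $R^{O_n(1)}(\log C)^{O(1)}$ operations.
\end{prop}
\begin{proof}
Recall that $\rho_J=1$. So $f=P_Jw$ is supported in $|y|\le2$, and it has frequency $R$ by Lemma~\ref{size}. The same is true of $f/G$. Let $a_k$ be the Fourier coefficients of $f/G$ on the cube $[-R/2,R/2]^n$, and put
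$$
f_1(y)=G(y)\sum_{\max|k_i|\le R^3}a_k\exp(2\pi i\,k\cdot y/R).
$$
We claim that $\|f-f_1\|_*$ is negligible. The omitted coefficients satisfy $a_k\ll_i(R^2/|k|)^i$ for every $i$. The full series is the periodization of $f/G$, which agrees with $f/G$ on $|y|<R-2$. Outside this region, $G$ and its derivatives are smaller than any power of $R$. This proves the claim.

By \eqref{apriori} we may replace $f$ by $f_1$. The $a_k$ are computed by Riemann sums as before. Each term of $f_1$ is a multiple of some $W(0,b)G$, so Lemma~\ref{gauss} applies to it.
\end{proof}

\subsection{The algorithm}

The total number of labels can be much larger than $(N\rho)^6$. This is because $m_i\ge1$ even when $\ell_i$ is tiny, which happens when $g_0$ is high in a cusp. The following statement removes the excess. It is proved in Sec.~\ref{negligible}.

\begin{prop}\label{active}
There is a fast test which divides the labels of level $j<J$ into \emph{active} and \emph{idle} ones, such that:
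\begin{enumerate}
\item all entries in the table of an idle label are negligible;
\item the number of active labels is $O\big(R_j^{12n}(N\rho_j)^6\log C\big)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Thm.~\ref{sums}]
Write the $m$ given sums as $S_0(U,w)$. The algorithm has two passes.

The first pass builds sorted lists $\mathcal L_0,\dots,\mathcal L_{J-1}$ of labels, without repetitions. The list $\mathcal L_0$ consists of the active labels of the $m$ given operators. Suppose that $\mathcal L_j$ is known and $j+1<J$. For each $L\in\mathcal L_j$, form the operators $(U_L)_p$ of Lemma~\ref{subdivide}. Their active labels at level $j+1$ make up $\mathcal L_{j+1}$. Since $J$ is fixed, all operators that occur are moderate.

The second pass computes the tables of the labels in $\mathcal L_j$, for $j=J-1,\dots,0$ in turn. By Lemma~\ref{subdivide}, each entry is a sum of numbers $S_{j+1}((U_L)_p,w_p)$. If $j+1=J$, these are computed by Prop.~\ref{last}. Otherwise they are obtained by Prop.~\ref{lookup} from the tables of level $j+1$, where the table of an idle label is replaced by zero. A final application of Prop.~\ref{lookup} gives the $m$ sums.

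We have two bounds for the length of $\mathcal L_j$. The operators $(U_L)_p$ do not depend on the table entry, so $\#\mathcal L_{j+1}\ll N(\eta_j/\eta_{j+1})\,\#\mathcal L_j$. Hence
$$
\#\mathcal L_j\ll\frac m{N\eta_j}.
$$
On the other hand $(N\rho_j)^6=|N\tau|^3(N\eta_j)^9$, so Prop.~\ref{active} gives
$$
\#\mathcal L_j\ll R_j^{12n}|N\tau|^3(N\eta_j)^9\log C.
$$
Take the geometric mean of these bounds with weights $9/10$ and $1/10$. The factor $N\eta_j$ cancels, and at every level we get
$$
\#\mathcal L_j\ll m^{9/10}|N\tau|^{3/10}R_J^{2n}\log C.
$$

Since $N(\eta_j/\eta_{j+1})=|N\tau|^{1/(3J)}$, the work spent on one label in both passes is at most $|N\tau|^{1/(3J)}R_J^{O_n(1)}(\log C)^{O(1)}$. The total number of operations is therefore
$$
\ll\big(m+m^{9/10}|N\tau|^{3/10}\big)\,|N\tau|^{1/(3J)}\,R_J^{O_n(1)}(\log C)^{O(1)}.
$$
First choose $J\ge nB/\varepsilon$, so that $|N\tau|^{1/(3J)}\le C^{\varepsilon/3}$. Then choose $\theta$ so small that the factor $R_J^{O_n(1)}$ is at most $C^{\varepsilon/3}$. This gives the asserted running time.

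At each level we commit a negligible error, and the errors of the previous level are multiplied by $O_A(C^{O(1)})$. As there are $J+1$ levels, the final error is $O_A(C^{B''-\theta A})$ with $B''$ independent of $A$. We finish by choosing $A\ge(B''+\lambda)/\theta$.
\end{proof}

\section{Negligible part}\label{negligible}

We now prove Prop.~\ref{active}, keeping the notation of Sec.~\ref{labels}. Call the label $L=(g_0,z_0)$ \emph{active} if
\begin{equation}\label{test}
\dist\big(2[v_i,z_0],\Z\big)\le\ell_i\qquad\text{for $i=1,\dots,2n$,}
\end{equation}
and \emph{idle} otherwise. This can be tested fast.

\begin{proof}[Proof of Prop.~\ref{active}(1)]
Suppose that \eqref{test} fails for $i$, and put $v=v_i$ and $\mu=\exp(4\pi i[v,z_0])$. Then $|\mu-1|\ge\ell_i$. By Lemma~\ref{invariance}(2),
$$
(\mu-1)^AS_j(U_L,\Upsilon_k)=\Theta\big(U_L^{-1}(W(2v)-1)^AP_j\Upsilon_k\big).
$$
Write $W(2\xi v)=\exp(\xi X)$. Then $X$ is a linear combination of the operators in Lemma~\ref{size}, with coefficients $O(\|v\|_\nu)$ at the place $\nu$. Thus $XP_j=P_j\tilde X$, where $\tilde X$ has order at most $1$ and its coefficients and their derivatives are $O(\|\rho v\|)$. As $\Upsilon_k$ has frequency $R^2$, we get
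$$
\|\tilde X^A\Upsilon_k\|_{2n+2}\ll\|\rho v\|^AR^{2A+4n+4}=\ell_i^A\,R^{4n+4-A}.
$$
We also have the identity
$$
(W(2v)-1)^A=\int_{[0,1]^A}W\big(2(\xi_1+\dots+\xi_A)v\big)\,X^A\,d\xi_1\cdots d\xi_A.
$$
Now \eqref{Sbound} gives $(\mu-1)^AS_j(U_L,\Upsilon_k)\ll C^{O(1)}\ell_i^AR^{-A}$. Dividing by $(\mu-1)^A$ proves the claim.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{active}(2)]
Fix $g_0$, and give the torus $V^2/g_0\Lambda$ its Haar probability measure. The cells
$$
z_0+\sum_i[0,1/m_i)\,v_i
$$
are disjoint, and each has measure $\prod_im_i^{-1}$.

Suppose that $z=z_0+z'$ lies in the cell of an active label. Since $\rho_\nu\ge1$, we have $\|z'\|\le\|\rho z'\|\ll1$ and $\|v_i\|\le\ell_i$. So $[v_i,z']\ll\ell_i$, and therefore
\begin{equation}\label{slab}
\dist\big(2[v_i,z],\Z\big)\ll\ell_i\qquad\text{for all $i$.}
\end{equation}
The form $[\ ,\ ]$ is nondegenerate and integral on $g_0\Lambda$. Hence $z\mapsto(2[v_i,z])_i$ is a surjective homomorphism from $V^2/g_0\Lambda$ to $(\R/\Z)^{2n}$, and it preserves Haar measure. The set defined by \eqref{slab} thus has measure $\ll\prod_i\min(1,\ell_i)$. It follows that the number of active $z_0$ is
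$$
\ll\prod_i\lceil\ell_i\rceil\min(1,\ell_i)\ll\prod_i\ell_i\ll R^{6n}(N\rho)^2,
$$
by \eqref{product}. Multiplying by the number \eqref{linearcount} of linear parts completes the proof.
\end{proof}

\section{Application: values of zeta and $L$-functions}\label{application}

\begin{proof}[Proof of Thm.~\ref{main}]
Prop.~\ref{Ltosums} reduces the problem to $O(q_0\log C)$ sums of the form \eqref{basic} with a common $\tau$, and $|N\tau|\asymp T$. Setting them up takes $q_0(\log C)^{O(1)}$ operations. Group the sums according to the ideal $\fa$, which takes $O(1)$ values. Apply Thm.~\ref{sums} to each group, with $\varepsilon/2$ in place of $\varepsilon$, and with $\lambda$ increased so as to absorb the polynomially bounded coefficients. This gives the first assertion.

For a fixed $\chi$ and large $t$ we have $q_0\ll1$ and $C\asymp T\asymp t^n$, which gives the second.
\end{proof}

\begin{cor}
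Let $\mathfrak A$ be a fixed narrow ray class of $K$. For $0\le\sigma\le1$ and $t\ge2$, the partial zeta value $\zeta(\sigma+it,\mathfrak A)$ can be computed with error $O(t^{-\lambda})$ in $O(t^{3n/10+\varepsilon})$ bit operations.
\end{cor}
\begin{proof}
Let $\fm$ be the modulus. By orthogonality, $\zeta(s,\mathfrak A)$ is a fixed linear combination of the functions
$$
L(s,\chi)\prod_{\fp\mid\fm}\big(1-\chi(\fp)N\fp^{-s}\big),
$$
where $\chi$ runs over the primitive characters which induce the ray class characters modulo $\fm$.
\end{proof}

\begin{exam}
Let $K$ be quadratic. Its partial zeta functions and Hecke $L$-functions can be evaluated at height $t$ in time $t^{3/5+\varepsilon}$. Thus the exponent $7/8$ of \cite{Vishe} becomes $3/5$ for dihedral holomorphic and Maass forms.
\end{exam}

\begin{exam}
Let $K$ be a quintic field with Galois group $S_5$. The approximate functional equation has length about $t^{5/2}$ for $\zeta_K$, and about $t^2$ for the Artin $L$-function $\zeta_K/\zeta$. Thm.~\ref{main} evaluates $\zeta_K(1/2+it)$ in time $t^{3/2+\varepsilon}$.
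\end{exam}

\begin{exam}
Let $K=\Q(i)$ and $\chi_k((x))=(x/|x|)^{4k}$. This character corresponds to a cusp form of weight $4k+1$ with complex multiplication. At $s=1/2$ we have $T\asymp k^2$. So the central value $L(1/2,\chi_k)$ is computed in time $k^{3/5+\varepsilon}$, while the approximate functional equation has about $k$ terms.
\end{exam}

\begin{exam}
Let $K$ be arbitrary, and suppose that the prime divisors of $\ff$ lie in a fixed finite set. Then $q_0\asymp q^{1/3}$, and the running time is
$$
O\big((q^{1/3}+C^{3/10})\,C^\varepsilon\big).
$$
This is always $O(C^{1/3+\varepsilon})$, which extends the bound of \cite{H3} for such conductors to all number fields. It is $O(C^{3/10+\varepsilon})$ as soon as $q\le T^9$.
\end{exam}

\begin{remark}
The field is fixed throughout, and we claim nothing in the discriminant aspect. Nor does the theorem give a saving for squarefree conductors at bounded height. The storage may be as large as the running time, and we have not tried to make the implied constants practical.
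\end{remark}

\end{document}
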